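\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}
\numberwithin{equation}{section}
\newcommand{\cS}{\mathcal S}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cR}{\mathcal R}
\newcommand{\bu}{\boldsymbol u}

\title{A counterexample to the Bollob\'as--Erd\H{o}s--Tuza conjecture, and smaller hitting sets for some special graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $h(G)$ be the least number of vertices needed to meet all maximum independent sets of an $n$-vertex graph $G$. Bollob\'as, Erd\H{o}s and Tuza conjectured that $\alpha(G)=\Omega(n)$ forces $h(G)=o(n)$. Cheng, Huang, Rong and Xu confirmed this for disk graphs and for even-hole-free graphs, with the bound $O(n/\log n)$. We prove the following.
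\begin{enumerate}
\item The conjecture is false. For every $c<\frac12$ there are arbitrarily large graphs of bounded chromatic number with $\alpha(G)\ge cn$ and $h(G)=\Omega(n)$. The range of $c$ is best possible.
\item Every disk graph satisfies $h(G)=O(n/\alpha(G))$, which is tight.
\item Every even-hole-free graph satisfies $h(G)=O(n\log^{10}n/\alpha(G))$.
\end{enumerate}
The first result also disproves a conjecture of Friedgut, Kalai and Kindler on random induced subgraphs.

\medskip
\noindent{\it Key words and phrases\/}: Bollob\'as--Erd\H{o}s--Tuza conjecture, maximum independent set, hitting set

\smallskip
\noindent{\it AMS subject classifications\/}: 05C69, 05D40
\end{abstract}

\section{Introduction}
\subsection{Overview}
A set of vertices of a graph $G$ is a \emph{hitting set} if it meets every maximum independent set, and $h(G)$ is the minimum size of a hitting set. Equivalently, $h(G)$ is the least number of vertices whose deletion lowers the independence number $\alpha(G)$. The following conjecture of Bollob\'as, Erd\H{o}s and Tuza dates from the early 1990s.

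\begin{conj}[see \cite{CG}]\label{conj:BET}
For every fixed $c>0$, the $n$-vertex graphs with $\alpha(G)\ge cn$ satisfy $h(G)=o(n)$.
\end{conj}

A theorem of Hajnal~\cite{Hajnal} gives $h(G)=1$ when $\alpha(G)>n/2$. Alon~\cite{Alon} proved that $h(G)=O(\sqrt{n\log n})$ for regular graphs with $\alpha(G)\ge(\frac14+\varepsilon)n$. He also showed that shift graphs have $\alpha(G)>n/4$ and $h(G)>\sqrt n/2$. As far as we know, no lower bound of larger order has been found since. Recently Bai, Chang and Yan~\cite{BCY} reduced Conjecture~\ref{conj:BET} to regular graphs of linear degree, and found examples of linear degree with $h(G)=\Omega(\sqrt n)$.

Most other work concerns special classes. For graphs with $\alpha(G)=\Omega(n)$, Cheng, Huang, Rong and Xu~\cite{CHRX} proved $h(G)=O(n/\log n)$ for disk graphs and even-hole-free graphs, and $h(G)=O(\sqrt n)$ for circle graphs. Cheng and Xu~\cite{CX} proved the conjecture for graphs with no induced $K_{s,t}$; see also~\cite{ALXZ,HLS}. The last conjecture in~\cite{CHRX} predicts that, for every $\varepsilon>0$, some graphs with linear independence number have $h(G)\ge n^{1-\varepsilon}$.

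\subsection{Our contributions}
Our main result disproves Conjecture~\ref{conj:BET}. In particular, it confirms the prediction just mentioned.

\begin{theorem}\label{thm:main}
For every $0<c<\frac12$ there are constants $\varepsilon>0$ and $C$ such that, for infinitely many $n$, some $n$-vertex graph $G$ satisfies
\[
\alpha(G)\ge cn,\qquad h(G)\ge\varepsilon n,\qquad \chi(G)\le C.
\]
\end{theorem}

One cannot take $c=\frac12$: deleting one vertex and applying Hajnal's theorem shows that $h(G)\le2$ whenever $\alpha(G)\ge n/2$.

For two of the classes studied in~\cite{CHRX}, the hitting sets are far smaller than was known. Recall that a \emph{disk graph} is an intersection graph of closed disks in the plane.

\begin{theorem}\label{thm:disk}
Every $n$-vertex disk graph satisfies $h(G)\le 2000\,n/\alpha(G)$.
\end{theorem}

A disjoint union of equal cliques has $h(G)=n/\alpha(G)$, so this is tight up to the constant. A graph is \emph{even-hole-free} if it has no induced cycle of even length.

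\begin{theorem}\label{thm:even}
If an $n$-vertex graph $G$ has a tree decomposition in which every bag has independence number at most $a$, then $h(G)\le 6an/\alpha(G)$. Consequently, every even-hole-free graph on $n\ge2$ vertices satisfies $h(G)=O(n\log^{10}n/\alpha(G))$.
\end{theorem}

When $\alpha(G)=\Omega(n)$, these theorems replace the bound $O(n/\log n)$ of~\cite{CHRX} by $O(1)$ and $O(\log^{10}n)$, respectively.

The graphs of Theorem~\ref{thm:main} are made of many small \emph{units}. A few of the units, the \emph{guards}, force every independent set to miss a fixed number of units, but leave much freedom in the choice of these units. We use this freedom to miss all units that contain a deleted vertex. The difficulty is that guards can be deleted too. We therefore overlay many copies of the structure, so that each guard has many roles, and add new guards which select the copies to be used.

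Several ingredients are borrowed. The overlay uses shifts by nearly orthogonal vectors, an idea from the Ruzsa--Szemer\'edi graphs of Fischer et al.~\cite{FLNRRS}; see also~\cite{AMS}. The selection mechanism combines random concentrators~\cite{Pinsker}, Bene\v{s} networks~\cite{Benes}, and the standard translations of circuits into clauses and of clauses into independent sets~\cite{Tseitin,Karp}. The alternation of composition and amplification is reminiscent of Dinur's proof of the PCP theorem~\cite{Dinur}. The units themselves are built from graphs of Alon~\cite{Alon}.

\medskip
{\bf\noindent Structure of this paper.} Section~\ref{sec:warm} proves Theorems~\ref{thm:disk} and~\ref{thm:even}. Section~\ref{sec:frame} sets up the framework for the counterexample, and Section~\ref{sec:main} proves Theorem~\ref{thm:main}. Section~\ref{sec:rem} contains a further consequence and some open problems.

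\medskip
{\bf\noindent Notations.} Logarithms are to base $2$, and $[k]=\{1,\dots,k\}$. For a vertex set $A$, $N(A)$ is the set of vertices with a neighbor in $A$. Boolean circuits have fan-in two.

\section{Warm-ups}\label{sec:warm}
\subsection{Basics}
Both upper bounds use an exchange argument that also appears in~\cite{CHRX,CX}.

\begin{lemma}\label{lem:exchange}
Let $A\subseteq T\subseteq V(G)$ with $A$ independent. If $\alpha(G[N(A)\setminus T])<|A|$, then $T$ is a hitting set.
\end{lemma}
\begin{proof}
If an independent set $I$ avoids $T$, then $(I\setminus N(A))\cup A$ is a larger independent set.
\end{proof}

\subsection{Disk graphs: Proof of Theorem~\ref{thm:disk}}
We may assume that $\alpha=\alpha(G)\ge26$. Fix a maximum independent set $I$, and write $\rho(v)$ for the radius of a disk $v$. For $t=1,\dots,\lfloor\alpha/26\rfloor$, let $B_t$ be a smallest disk in the plane that contains $26$ members of $I\setminus(A_1\cup\dots\cup A_{t-1})$, and let $A_t$ consist of $26$ such members. Put $\rho_t=\rho(B_t)$ and
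\[
T_t=A_t\cup\{v\in N(A_t):\rho(v)<\rho_t/3\}.
\]
Each member of $N(A_t)\setminus T_t$ contains a disk of radius $\rho_t/3$ that meets $B_t$. This smaller disk lies within distance $5\rho_t/3$ of the center of $B_t$. By comparing areas, at most $25$ members of $N(A_t)\setminus T_t$ are pairwise disjoint. So $T_t$ is a hitting set by Lemma~\ref{lem:exchange}.

A member of $I$ lies in at most one $T_t$. Let $v\notin I$, and let $B$ be the disk of radius $3\rho(v)$ concentric with $v$. For each $t$ with $v\in T_t$, choose a neighbor $u_t\in A_t$ of $v$. If $\rho(u_t)\ge\rho(v)$, then $u_t\cap B$ contains a disk of radius $\rho(v)$, so this happens at most $9$ times. Otherwise $u_t\subseteq B$. This happens at most $25$ times, since otherwise $B$ would have been a smaller choice than $B_t$ at the first such $t$. Hence every vertex lies in at most $34$ of the sets $T_t$, and $h(G)\le34n/\lfloor\alpha/26\rfloor\le2000n/\alpha$. \qed

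\subsection{Even-hole-free graphs: Proof of Theorem~\ref{thm:even}}
Chudnovsky, Gartland, Hajebi, Lokshtanov and Spirkl~\cite{CGHLS} proved that every even-hole-free graph on $n\ge2$ vertices has a tree decomposition whose bags have independence number $O(\log^{10}n)$. So only the first assertion needs proof, and we may assume that $\alpha=\alpha(G)\ge2a$.

Root the tree. By duplicating bags, assume that each node has at most two children. Let $\tau(v)$ be the subtree of nodes whose bags contain $v$, and fix a maximum independent set $I$. We prune the tree in steps, calling $u\in I$ \emph{intact} as long as no node of $\tau(u)$ has been removed.

While more than $a$ vertices are intact, choose a lowest node $t$ such that the remaining subtree $R$ rooted at $t$ contains $\tau(u)$ for at least $a+1$ vertices $u\in I$. Let $A$ consist of $a+1$ such vertices, let $T$ be the set of all $v$ for which the highest node of $\tau(v)$ lies in $R$, and remove $R$. The set $N(A)\setminus T$ lies in the bag of $t$, so $T$ is a hitting set by Lemma~\ref{lem:exchange}.

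At most $3a$ vertices stop being intact in one step: at most $a$ in the bag of $t$, and at most $a$ for each child of $t$. We therefore obtain at least $(\alpha-a)/(3a)\ge\alpha/(6a)$ pairwise disjoint hitting sets. \qed

\section{A general framework for graphs without small hitting sets}\label{sec:frame}
\subsection{Systems}
\begin{defn}
A \emph{system with $k$ colors} consists of a finite set $V$ of \emph{units} and the following data.
\begin{enumerate}[(a)]
\item A partition $V=F\cup P$ into \emph{free units} and \emph{guards}. The set $F$ is nonempty and is partitioned into \emph{layers} of equal size. The set $P$ is partitioned into color classes $P_1,\dots,P_k$ of equal size, possibly zero.
\item Integers $D_F$ and $D_P$. A set $H\subseteq V$ is \emph{admissible} if it contains exactly $D_F$ units of every layer and exactly $D_P$ guards.
\item Three \emph{modes} for each guard, and a symmetric \emph{conflict} relation on $P\times[3]$. Conflicts occur only between guards of different colors.
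\item For each guard and each mode, a set of units which the guard \emph{targets} in that mode.
\end{enumerate}
The data in (a) and (b) form the \emph{shape} of the system. The \emph{guard ratio} is $\pi=|P|/|F|$, and the \emph{omission rate} $\eta$ is $D_F$ divided by the size of a layer.
\end{defn}

A \emph{state} $\phi$ assigns modes to some of the guards, without conflicts. The other guards are \emph{idle}. For a unit $v$, let $B_\phi(v)\subseteq[k]$ be the set of colors of the non-idle guards that target $v$ in their assigned modes. We call $v$ \emph{blocked} if $B_\phi(v)=[k]$.

\begin{defn}
A system with $k$ colors is \emph{sound} if for every state there is an admissible set $H$ with
\begin{equation}\label{eq:sound}
k^2\cdot\#\{\text{unblocked units in }H\}\le\#\{\text{idle guards outside }H\}.
\end{equation}
A set $Z\subseteq V$ is \emph{$s$-repairable} if there are an admissible set $H\supseteq Z$ and a state $\phi$ whose idle guards are exactly those in $H$, such that $|B_\phi(v)|\le s$ for all $v\notin H$.
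\end{defn}

\subsection{From systems to graphs}
\begin{lemma}\label{lem:graph}
Suppose that, in a sound system with $k$ colors, every set of at most $t$ units is $s$-repairable. Let $\Gamma$ be a graph with $V(\Gamma)\subseteq[k]$ and $h(\Gamma)>s+1$. Then there is a graph $G$ with
\[
|V|\le|G|\le(1+3\pi)|F||\Gamma|,\quad \alpha(G)\ge(1-\eta)|F|\alpha(\Gamma),\quad h(G)>t,\quad \chi(G)\le k(3k+1).
\]
\end{lemma}
\begin{proof}
Take one copy of $\Gamma$ for each free unit. For each guard of color $j$, take three copies of $\Gamma-j$, one per mode, and join them completely to one another. Join two copies completely if they correspond to conflicting modes. Finally, if a guard $u$ of color $j$ targets $v$ in mode $a$, join all vertices of the copy $(u,a)$ to the vertex $j$ of every copy belonging to $v$, wherever this vertex exists.

Label a vertex of a guard by the color, the mode and its name in $\Gamma$, and a vertex of a free unit by its name in $\Gamma$. This is a proper coloring with at most $k(3k+1)$ labels.

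Let $D$ be the size of an admissible set, and let $I$ be independent in $G$. Then $I$ meets at most one copy in each unit. The guards that it meets, with the corresponding modes, form a state. The set $I$ misses every idle guard. It also misses every blocked unit, because all vertices of such a unit have neighbors in $I$. By~\eqref{eq:sound}, $I$ misses at least $D$ units, so $|I|\le(|V|-D)\alpha(\Gamma)$.

Now let $T\subseteq V(G)$ with $|T|\le t$. Let $H$ and $\phi$ repair the set of units meeting $T$. For each $v\notin H$, choose a maximum independent set of $\Gamma$ that avoids $B_\phi(v)$ and, if $v$ is a guard, the color of $v$. Place it in the copy belonging to $v$, using the mode $\phi(v)$ if $v$ is a guard. The union is independent, avoids $T$, and has size $(|V|-D)\alpha(\Gamma)$. Hence $h(G)>t$ and $\alpha(G)=(|V|-D)\alpha(\Gamma)\ge(1-\eta)|F|\alpha(\Gamma)$.
\end{proof}

\subsection{Programs}
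We create new guards by the following operation. A \emph{program} on a set $V$ has finitely many \emph{sites}, each with three modes, and a symmetric conflict relation between modes of distinct sites. Each mode has a \emph{target}, which is a subset of $V\times[k]$. A \emph{run} assigns modes to some of the sites without conflicts, and \emph{misses} the other sites. It \emph{hits $v$ in color $j$} if $(v,j)$ lies in the target of an assigned mode.

Let $V$ be the unit set of a system with $k\ge2$ colors. To \emph{install} the program, choose disjoint nonempty sets $C_{\sigma,j}$ of free units, one for each site $\sigma$ and color $j$. Every unit of $C_{\sigma,j}$ becomes a \emph{new guard} of color $j$ representing $\sigma$. In mode $a$, it targets those $v$ for which $(v,j)$ lies in the target of $(\sigma,a)$. Two new guards of different colors conflict if they represent the same site in different modes, or distinct sites in conflicting modes. No other conflicts are added.

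\begin{lemma}\label{lem:install}
After a program is installed, the following hold.
\begin{enumerate}[\rm(1)]
\item Every state $\phi$ induces a run which misses a site $\sigma$ only if some $C_{\sigma,j}$ is entirely idle. If this run hits $v$ in color $j$, then $j\in B_\phi(v)$.
\item Given a run, take any new guards representing sites that it does not miss, and give them the modes of their sites. This creates no conflict, and these guards put $j$ into $B_\phi(v)$ only if the run hits $v$ in color $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider the sites with a non-idle representative in every color. Representatives of different colors must agree, so all non-idle representatives of such a site have the same mode. Assign this mode to the site. A conflict between two such sites would give a conflict between two representatives of different colors. This proves (1), and (2) follows from the definition.
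\end{proof}

\section{The counterexample: Proof of Theorem~\ref{thm:main}}\label{sec:main}
\subsection{The inductive step}
Fix the absolute constants $m=2^{63}$, $r=256m^2$, $K=2^{20}$ and $S=m^6$. Throughout this section, $d$ is a power of two exceeding a sufficiently large absolute constant, and
\[
b=(2m)^d,\quad p=2^{d/2^{12}},\quad M=p^{16},\quad q=b/p^3,\quad g=4^{d/m},\quad k=2^{d/m^5}.
\]
These six numbers are powers of two, grow exponentially with $d$, and are squared when $d$ is doubled. They satisfy
\begin{equation}\label{eq:par}
p^K=b^4,\qquad g^{2K+3}\le\sqrt p,\qquad k^{10}\le g,\qquad (K+1)(r+4)\le S/2.
\end{equation}
Call a system with $n$ units \emph{$d$-good} if it has $k$ colors, it is sound, $\pi\le p^{-1/2}$, $\eta\le1/p$, and every set of at most $b^{-18}n$ units is $S$-repairable.

\begin{prop}\label{prop:step}
If there is a $2d$-good system with $n'$ units, then there is a $d$-good system with at least $2n'$ units.
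\end{prop}

We also need a result of Alon~\cite[Theorem~1.4]{Alon}: if $\ell$ is even and $4t^2\le\ell$, then some graph on $2^\ell$ vertices has independence number $\sum_{i\le\ell/2-t}\binom{\ell}{i}$ and hitting number $\Theta(t^2)$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In Alon's result, choose first $t$ and then $\ell$ large. This gives a graph $\Gamma$ with $h(\Gamma)>S+1$ and $\alpha(\Gamma)>c|\Gamma|$. Fix $d$ so large that $k\ge|\Gamma|$ and $(1-1/p)\alpha(\Gamma)\ge c(1+3p^{-1/2})|\Gamma|$.

The system with one free unit, no guards and $D_F=D_P=0$ is $2^jd$-good for every $j$. Applying Proposition~\ref{prop:step} $j$ times gives a $d$-good system with at least $2^j$ units. Lemma~\ref{lem:graph} turns it into a graph with at least $2^j$ vertices that has the required properties, with $\varepsilon=b^{-18}/(3k)$ and $C=k(3k+1)$.
\end{proof}

The rest of the section proves Proposition~\ref{prop:step}.

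\subsection{A pattern of overlapping blocks}
Let $X=\{-m+1,\dots,m\}^d$, so that $|X|=b$. We identify $X$ with the bit strings of length $\log b$, and $[M]$ with $\mathbb F_2^{\log M}$.

\begin{lemma}\label{lem:pattern}
There are a set $Y$ disjoint from $X$ with $|Y|\le(g-1)b$, a partition of $Y$ into equal parts $Y^1,\dots,Y^k$, and elements $f(i,x,j)\in Y^j$ for $i\in[M]$, $x\in X$, $j\in[k]$, such that the following hold. Here $Y_i$ denotes the image of $f(i,\cdot,\cdot)$.
\begin{enumerate}[\rm(1)]
\item For each $i$, the map $f(i,\cdot,\cdot)$ is injective.
\item For $i'\ne i$ and $x\in X$, at most one $j$ satisfies $f(i',x,j)\in Y_i$.
\item For each $i$ and $x$, fewer than $r$ colors $j$ satisfy $f(i',x,j)\in Y_i$ for some $i'\ne i$.
\item The elements of $Y$ are encoded by $O(d)$ bits. The map $(i,x)\mapsto(f(i,x,j))_{j\in[k]}$ has a circuit with $kd^{O(1)}$ gates. So does the test whether $y\in Y_i$, for each fixed $y$.
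\end{enumerate}
\end{lemma}
\begin{proof}
Choose a uniformly random linear map $L:\mathbb F_2^{\log M}\to\mathbb F_2^d$ and independent uniformly random vectors $h_t\in\mathbb F_2^d$ for $t\in[r]\times[k]$. Let $\bu_{i,t}\in\{\pm1\}^d$ be $(-1)^{Li+h_t}$, taken coordinatewise. If $(i,t)\ne(i',t')$, then $\langle\bu_{i,t},\bu_{i',t'}\rangle$ is a sum of $d$ independent signs, and it depends only on $i-i'$, $t$ and $t'$. Since $2M(rk)^2e^{-d/200}+2(rk)^2e^{-d/(2r^2)}<1$, Hoeffding's inequality gives a choice with
\[
|\langle\bu_{i,t},\bu_{i',t'}\rangle|\le d/10\quad\text{for }(i,t)\ne(i',t'),\qquad
|\langle\bu_{i,t},\bu_{i,t'}\rangle|\le d/r\quad\text{for }t\ne t'.
\]

Call $t$ \emph{exceptional for $(i,x)$} if $|\langle x,\bu_{i,t}\rangle|>d/10$. Fewer than $r$ indices are exceptional. Otherwise a signed sum $\boldsymbol w$ of $r$ of the vectors $\bu_{i,t}$ has $\|\boldsymbol w\|^2\le2rd$ and $\langle x,\boldsymbol w\rangle>rd/10$. As $\|x\|^2\le m^2d$, Cauchy--Schwarz then gives $r<200m^2$, a contradiction.

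We may therefore let $\ell(i,x)$ be the least $\ell\in[r]$ such that no index $(\ell,j)$ is exceptional for $(i,x)$. Put
\[
Y^j=[r]\times\{j\}\times\{-m,\dots,m+1\}^d,\qquad
f(i,x,j)=(\ell,\,j,\,x+\bu_{i,(\ell,j)}),\quad\text{where }\ell=\ell(i,x).
\]
Then $|Y|\le rke^{d/m}b\le(g-1)b$, and (1) is clear. For (4), note that $\ell(i,x)$ is found by computing $rk$ inner products. Moreover, $(\ell,j,z)\in Y_i$ exactly when $x=z-\bu_{i,(\ell,j)}$ lies in $X$ and has $\ell(i,x)=\ell$.

Suppose that $f(i',x,j)=f(i,x_0,j)$ with $i'\ne i$. Then $\ell:=\ell(i',x)=\ell(i,x_0)$ and $x=x_0+\bu_{i,(\ell,j)}-\bu_{i',(\ell,j)}$. No index $(\ell,j')$ is exceptional for $(i,x_0)$, so
\[
\langle x,\bu_{i,(\ell,j)}\rangle\ge0.8d,\qquad |\langle x,\bu_{i,(\ell,j')}\rangle|\le0.3d\quad\text{for all }j'\ne j.
\]
These inequalities determine $j$ from $i,i',x$, which gives (2). The first one says that $(\ell,j)$ is exceptional for $(i,x)$, which gives (3).
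\end{proof}

We call the elements of $X\cup Y$ \emph{addresses}, and write $A(i,x)=\{x\}\cup\{f(i,x,j):j\in[k]\}$. For fixed $i$, these sets partition $X\cup Y_i$.

\subsection{A program that selects blocks}
The next program chooses $i$, and then discards $q$ of the sets $A(i,x)$ and all addresses in $Y\setminus Y_i$. It is essential that it has far fewer than $b$ main sites. We say that a run \emph{covers} an address if it hits it in all $k$ colors.

\begin{lemma}\label{lem:program}
There is a program on $X\cup Y$ with at most $k^3gb/p$ \emph{main} sites, and at most $k^2$ further sites \emph{attached} to each $y\in Y$, such that the following hold.
\begin{enumerate}[\rm(1)]
\item For every $i\in[M]$ and $Q\in\binom Xq$, some run misses no site and hits each address in $\bigcup_{x\notin Q}A(i,x)$ in at most four colors.
\item For every run that misses $a$ main sites, there are $i\in[M]$ and $Q\in\binom Xq$ with two properties. For all but at most $a$ elements $x\in Q$, the run covers all of $A(i,x)$. Also, it covers each $y\in Y\setminus Y_i$, unless it misses a site attached to $y$.
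\end{enumerate}
\end{lemma}
\begin{proof}
Put $J=gb/p^2$, and add dummy addresses so that there are exactly $Jp^2$ addresses. Dummies are omitted from all targets below.

\begin{claim}\label{cl:ranges}
There are four partitions of the addresses into $J$ parts of size $p^2$, whose $4J$ parts we call \emph{ranges}, such that any set of at most $J/p$ addresses can be matched to distinct ranges containing them.
\end{claim}
\begin{poc}
Choose the partitions independently and uniformly at random, with numbered parts. If Hall's condition fails, then for some $w\le J/p$ there are $w$ addresses and $w$ ranges which include every range meeting these addresses. If the four partitions contribute $a_1,\dots,a_4$ of these ranges, this has probability at most $\prod_s(a_s/J)^w\le(w/4J)^{4w}$. Finally,
\[
\sum_{1\le w\le J/p}\binom{Jp^2}{w}\binom{4J}{w}\Big(\frac{w}{4J}\Big)^{4w}
\le\sum_{1\le w\le J/p}\Big(\frac{e^2p^2w^2}{64J^2}\Big)^w\le\sum_{w\ge1}8^{-w}<1.\qedhere
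\]
\end{poc}

Since $4J$ is a power of two, there is a Bene\v{s} network~\cite{Benes,Leighton} with $4J$ inputs and $4J$ outputs. This is an acyclic digraph with $O(J\log J)$ nodes and out-degrees at most two, in which every bijection from inputs to outputs is realized by vertex-disjoint paths. Identify the outputs with the ranges. For each output $\nu$, fix a bijection $E_\nu$ from $\mathbb F_p^2$ onto its range. Fix distinct $\omega_1,\dots,\omega_k\in\mathbb F_p$. As $(k+1)q\le J/p$, we can reserve $k+1$ inputs for each of the $q$ words $w\in\{0,1\}^{\log q}$.

\medskip\noindent\emph{From clauses to sites.}
A \emph{term} is a consistent conjunction of literals in Boolean variables. It carries a target, which is empty unless stated otherwise. A \emph{clause} is a disjunction $t_1\vee\dots\vee t_c$ of terms. We turn this clause into $c$ sites, using new variables $\beta_1,\dots,\beta_{c-1}$. The $s$-th site has the modes $t_s$, $\beta_{s-1}$ and $\neg\beta_s$, where the undefined literals $\beta_0$ and $\neg\beta_c$ are replaced by copies of $t_s$. Modes of distinct sites conflict if they contain opposite literals.

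The modes of a run are all true under some truth assignment. If the run misses none of the $c$ sites, then it uses some $t_s$: otherwise it would have to use $\neg\beta_1,\dots,\neg\beta_{c-1}$ and then $\beta_{c-1}$. Conversely, any one term $t_s$ can be used together with $\neg\beta_1,\dots,\neg\beta_{s-1}$ and $\beta_s,\dots,\beta_{c-1}$.

A condition tested by a circuit can be \emph{checked} by clauses with $O(1)$ terms per gate. We introduce a variable for each gate, a clause listing the rows of its truth table, and a clause asserting the output.

\medskip\noindent\emph{The clauses.}
The shared variables encode an index $i\in[M]$, an element $x_w\in X$ for each word $w$, and an element $z_v\in X$ for each shorter word $v$. They also encode a \emph{message} $\mu_\nu$ of $O(d)$ bits for each node $\nu$ of the network. Each address is a message, and one further message $*$ means ``blank''. Order $X$ lexicographically. The clauses come in \emph{modules}, each with its own auxiliary variables.

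\begin{enumerate}[(a)]
\item The module of a word $w$ checks, for each proper prefix $v$ of $w$, that $x_w<z_v$ if $v0$ is a prefix of $w$, and that $x_w\ge z_v$ otherwise. It also checks that the inputs reserved for $w$ carry the $k+1$ addresses in $A(i,x_w)$. This takes at most $k^2$ terms.

\item The module of a node $\nu$ that is not an output checks that $\mu_\nu=*$ or some out-neighbor of $\nu$ carries the same message. This takes $O(d)$ terms.

\item The module of an output $\nu$ has auxiliary variables $\xi,\zeta,\lambda_1,\dots,\lambda_k\in\mathbb F_p$ and messages $\theta_c$ for $c\in\mathbb F_p$. It contains the clause with $p$ terms
\[
\bigvee_{s\in\mathbb F_p}\big[\xi=s\text{ and }\theta_c=E_\nu(s,c)\text{ for all }c\in\mathbb F_p\big].
\]
It checks that $\mu_\nu\in\{*,\theta_\zeta\}$ and that $\lambda_j=\xi+\omega_j\zeta$ for all $j$, which takes $O(pd+kd^2)$ gates. Finally, for each $j$ it contains the clause
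\[
[\mu_\nu=*]\vee\bigvee_{c\in\mathbb F_p}[\lambda_j=c],
\]
where the term $[\lambda_j=c]$ has target $\{E_\nu(s,s'):s+\omega_js'=c\}\times\{j\}$. In all, this takes at most $k^2p$ terms.

\item The module of $y\in Y$ checks that an auxiliary bit $o$ is true exactly when $y\notin Y_i$. It also contains the clause $o\vee\neg o$, where the term $o$ has target $\{y\}\times[k]$. This takes at most $k^2$ terms.
\end{enumerate}
The sites from (d) are attached to $y$. The others are the main sites, and there are at most $qk^2+O(Jd^2)+4Jk^2p\le k^3gb/p$ of them.

\medskip\noindent\emph{Proof of (1).}
List $Q$ in increasing order as $(x_w)$, with the words in lexicographic order. Let $z_v$ be the least $x_w$ for which $w$ begins with $v1$. By Claim~\ref{cl:ranges}, the addresses in $\bigcup_{x\in Q}A(i,x)$ can be matched to ranges containing them. Send them from their inputs to these outputs along disjoint paths, and give all other nodes the message $*$. All clauses can now be satisfied. Use one true term in each clause, preferring $[\mu_\nu=*]$ whenever it is true.

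An address in $\bigcup_{x\notin Q}A(i,x)$ is carried by no node and is not hit by (d). It lies in four ranges. In each of them, it lies on at most one of the $k$ lines through the point that represents the message. So it is hit in at most four colors.

\medskip\noindent\emph{Proof of (2).}
Fix a truth assignment that makes all modes of the run true. It determines $i$. Call a module \emph{broken} if the run misses one of its sites. Each clause of an unbroken module is satisfied by a term that the run uses. This gives the assertion about $Y\setminus Y_i$.

Two unbroken words $w\ne w'$ have $x_w\ne x_{w'}$, as one sees by comparing both with $z_v$ for their longest common prefix $v$. So the addresses sent by unbroken words are all distinct. By (b), each of them can be followed through nodes carrying it until we reach a broken node or an unbroken output. In the second case it equals $E_\nu(\xi,\zeta)$, and (c) shows that it is covered. A broken node carries only one message, so it stops at most one address. At most $a$ modules of types (a)--(c) are broken. Hence $A(i,x_w)$ is covered for at least $q-a$ distinct elements $x_w$. Take any $Q\in\binom Xq$ containing them.
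\end{proof}

\subsection{Lifting}
Let $1/p\le\rho\le g^{-2}$. Suppose that, for each $i\in[M]$ and $x\in X$, we are given a sound system $\cS_{i,x}$ with $k$ colors. Suppose that these systems have a common shape on $V=F\cup P$, with at least $b^2/2$ layers, $\pi\le\rho$ and $\eta\le1/4$. We define their \emph{lift}.

Its units form the disjoint sets $V_x=F\times\{x\}$ for $x\in X$ and $V_y=P_j\times\{y\}$ for $y\in Y^j$. The units of the latter set are \emph{old guards} of color $j$. The \emph{block} $V(i,x)=\bigcup_{z\in A(i,x)}V_z$ is identified with $V$ by projection, and we place $\cS_{i,x}$ on it. The lift has all conflicts and all targets of these systems. For fixed $i$, the blocks are pairwise disjoint.

Each layer $\Lambda$ gives an \emph{enlarged layer} $\Lambda\times X$ with at most $2|F|/b$ units. Now install the program of Lemma~\ref{lem:program}, replacing each pair $(z,j)$ in a target by $V_z\times\{j\}$. Each $C_{\sigma,j}$ is a nonempty union of as few enlarged layers as possible, subject to
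\begin{equation}\label{eq:weights}
|C_{\sigma,j}|\ge4k^2|F|\quad\text{for main sites},\qquad |C_{\sigma,j}|\ge2k|P|\quad\text{for attached sites}.
\end{equation}
These sets have at most $5k^2|F|$ and $3k\rho|F|$ units, respectively. By~\eqref{eq:par}, their total size is at most
\begin{equation}\label{eq:total}
k\cdot\frac{k^3gb}{p}\cdot5k^2|F|+k\cdot k^2gb\cdot3k\rho|F|\le\frac{g^2\rho}{4}\,b|F|.
\end{equation}
So they can be chosen disjoint, by a rule that depends only on the common shape. The unused enlarged layers are the layers of the lift.

To define admissibility, take $i\in[M]$, $Q\in\binom Xq$, and a set $H_x$ admissible in $\cS_{i,x}$ for each $x\notin Q$. Consider
\begin{equation}\label{eq:H}
H=\bigcup_{y\in Y\setminus Y_i}V_y\ \cup\ \bigcup_{x\in Q}V(i,x)\ \cup\ \bigcup_{x\notin Q}H_x.
\end{equation}
This set contains $q|\Lambda|+(b-q)D_F$ units of each enlarged layer, which is a proportion of at most $\eta+p^{-3}\le1/2$. It contains $(|Y|-k(b-q))|P|/k+(b-q)D_P$ old guards. These numbers do not depend on our choices. We may therefore choose the two integers of the lift so that all sets~\eqref{eq:H} are admissible.

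\begin{lemma}\label{lem:lift}
The lift has the following properties.
\begin{enumerate}[\rm(1)]
\item Its shape depends only on the common shape of the $\cS_{i,x}$. It has at most $b|F|$ free units, guard ratio at most $g^2\rho$, and omission rate at most $\eta+p^{-3}$. The number of layers drops by a multiple of $k$, and by a proportion of at most $g^2\rho$.
\item It is sound.
\item Let $Z$ be a set of units. Suppose that, for some $i$, the set $Z\cap V(i,x)$ is $s$-repairable in $\cS_{i,x}$ for all but at most $q$ elements $x$. Then $Z$ is $(s+r+4)$-repairable in the lift.
\end{enumerate}
\end{lemma}
\begin{proof}
There are at most $g\rho b|F|$ old guards, so (1) follows from~\eqref{eq:total}.

For (2), take a state and the run that it induces. Let $i$ and $Q$ be given by Lemma~\ref{lem:program}(2). For $x\notin Q$, restrict the state to the guards of $\cS_{i,x}$, and let $H_x$ satisfy~\eqref{eq:sound} in that system. Define $H$ by~\eqref{eq:H}.

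A unit blocked in $\cS_{i,x}$ is blocked in the lift. So $k^2$ times the number of unblocked units in $\bigcup_{x\notin Q}H_x$ is at most the number of idle old guards outside $H$.

Now consider the rest of $H$. Each missed main site accounts for at most $|V|\le2|F|$ unblocked units, and each missed attached site for at most $|P|/k$. For every missed site $\sigma$, some $C_{\sigma,j}$ is entirely idle, and at least half of this set lies outside $H$. By~\eqref{eq:weights}, it supplies at least $k^2$ idle new guards outside $H$ for each unblocked unit that $\sigma$ accounts for. Summing gives~\eqref{eq:sound}.

For (3), choose $Q\in\binom Xq$ containing the exceptions. For $x\notin Q$, let $H_x$ and $\phi_x$ repair $Z\cap V(i,x)$. Then the set $H$ in~\eqref{eq:H} contains $Z$. Give the old guards outside $H$ their modes under the states $\phi_x$. Give the new guards outside $H$ the modes of the run in Lemma~\ref{lem:program}(1). Leave the guards in $H$ idle, and call the resulting assignment $\phi$.

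Every non-idle old guard lies in some $V_y$ with $y\in Y_i$. By Lemma~\ref{lem:pattern}(2), the non-idle guards of any system $\cS_{i',x'}$ with $i'\ne i$ therefore have a single color. So these systems cause no conflicts. Neither do the systems $\cS_{i,x}$ or the new guards, and thus $\phi$ is a state.

Let $v\notin H$, so that $v\in V(i,x)$ for some $x\notin Q$. The system $\cS_{i,x}$ contributes at most $s$ colors to $B_\phi(v)$, and the new guards contribute at most four. It remains to consider the systems $\cS_{i',x'}$ with $i'\ne i$ that contain $v$. If $v\in V_x$, they contribute fewer than $r$ colors in total, by Lemma~\ref{lem:pattern}(3). If $v$ is an old guard, they contribute only the color of $v$, by Lemma~\ref{lem:pattern}(2).
\end{proof}

\subsection{Composition}
Let $\cS'$ be a $2d$-good system on $V'=F'\cup P'$ with $n'$ units. It has $k^2$ colors, guard ratio at most $1/p$ and omission rate at most $p^{-2}$. Every set of at most $b^{-36}n'$ of its units is $S$-repairable.

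\begin{lemma}\label{lem:compose}
There is a sound system $\cC$ with $k$ colors, whose units are divided into $n'$ \emph{groups} of size $b^3$, with the following properties.
\begin{enumerate}[\rm(1)]
\item The guard ratio is at most $g^3/p$, the omission rate is at most $2p^{-2}$, and there are at least $(1-g^2/p)b^2$ layers. Each layer and each color class has at least $bn'/2$ units.
\item If at most $b^{-36}n'$ groups contain $q/2$ or more units of a set $Z$, then $Z$ is $(S/2+r+4)$-repairable.
\end{enumerate}
\end{lemma}
\begin{proof}
Take the system with $b^2$ one-element layers, no guards and $D_F=D_P=0$. Let $\cB$ be the lift of copies of this system, with $\rho=1/p$, and let $U$ be its set of $b^3$ units. By Lemma~\ref{lem:lift}, $\cB$ is sound, with guard ratio at most $g^2/p$ and omission rate at most $p^{-3}$. Any $q$ units meet at most $q$ blocks for a fixed $i$, so every set of at most $q$ units is $(r+4)$-repairable. The number of layers is a multiple of $k$ and is at least $(1-g^2/p)b^2$. Each layer and each color class has at least $b$ units.

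\begin{claim}\label{cl:psi}
There is a map $\psi:U\times[k]\to[k^2]$ with the following property. For every $W\subseteq[k^2]$ with $|W|\le S$, at most $q/2$ units $v$ have $\psi(v,j)\in W$ for $S/2$ or more colors $j$.
\end{claim}
\begin{poc}
Choose all values independently and uniformly. It suffices to consider $|W|=S$. A given unit is of the stated kind with probability at most $\binom{k}{S/2}(S/k^2)^{S/2}\le k^{-S/4}\le1/(2b^3)$. So there are $q/2$ such units with probability at most $2^{-q/2}$. There are at most $k^{2S}<2^{q/2}$ sets $W$.
\end{poc}

The units of $\cC$ are $V'\times U$. Each group $\{w\}\times U$ carries a copy $\cB_w$ of $\cB$. Regard the guards of $\cS'$ as the sites of a program, with the same modes and conflicts. For a guard $u$ of color $c$, the target of its mode $a$ consists of all pairs $((w,v),j)$ such that $u$ targets $w$ in mode $a$ and $\psi(v,j)=c$. Install this program by dividing the layers of $\cB_u$ equally among $C_{u,1},\dots,C_{u,k}$. Then $|C_{u,j}|\ge b^3/(2k)$.

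The layers of $\cC$ are the sets $F'\times\Lambda$, where $\Lambda$ is a layer of $\cB$. Take $H'$ admissible in $\cS'$, and $H_w$ admissible in $\cB_w$ for each $w\notin H'$. The set
\begin{equation}\label{eq:H2}
H=(H'\times U)\cup\bigcup_{w\notin H'}H_w
\end{equation}
has a fixed size and meets each layer in a fixed number of units. We choose the two integers of $\cC$ so that these sets are admissible. The omission rate is at most $p^{-2}+p^{-3}$, and the guard ratio is at most $(1+1/p)(1+g^2/p)-1$. Together with $|F'|\ge n'/2$, this gives (1).

To prove soundness, take a state $\phi$ of $\cC$. The induced run is a state $\phi'$ of $\cS'$. Let $H'$ satisfy~\eqref{eq:sound} for $\phi'$. For $w\notin H'$, let $H_w$ satisfy~\eqref{eq:sound} for the restriction of $\phi$ to the guards of $\cB_w$. Define $H$ by~\eqref{eq:H2}.

Suppose that $\phi'$ has $a$ idle guards outside $H'$. Since $\cS'$ has $k^2$ colors, at most $ak^{-4}$ units of $H'$ are unblocked. If $w$ is blocked by $\phi'$, then all of $\{w\}\times U$ is blocked by $\phi$. So $H'\times U$ contains at most $ab^3k^{-4}$ unblocked units. On the other hand, each of the $a$ idle guards $u$ gives an entirely idle set $C_{u,j}$, at least half of which lies outside $H_u$. There are thus at least $ab^3/(4k)\ge k^2\cdot ab^3k^{-4}$ idle new guards outside $H$. Adding the inequalities for the systems $\cB_w$ with $w\notin H'$ gives~\eqref{eq:sound}.

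For (2), let $H'$ and $\phi'$ repair the set of all $w$ whose group contains $q/2$ or more units of $Z$. For $w\notin H'$, apply Claim~\ref{cl:psi} with $W=B_{\phi'}(w)$. The units of $\cB_w$ singled out by the claim, together with the units of $Z$ in $\cB_w$, number at most $q$. Repair this set in $\cB_w$ by $H_w$ and $\phi_w$.

The set $H$ in~\eqref{eq:H2} contains $Z$. Use the states $\phi_w$, and give each new guard outside $H$ the mode of its site under $\phi'$. A unit outside $H$ receives at most $r+4$ colors from its own copy of $\cB$. By Lemma~\ref{lem:install}(2) and the choice of $H_w$, it receives fewer than $S/2$ colors from the new guards.
\end{proof}

\subsection{Amplification: Proof of Proposition~\ref{prop:step}}
Call the layers and color classes of $\cC$ its \emph{cells}. Let $\cR_0$ be the image of $\cC$ under a uniformly random permutation of its units that preserves every cell. It is sound and has the same shape as $\cC$. For $0\le s<K$, let $\cR_{s+1}$ be the lift of $Mb$ independent samples of $\cR_s$, with $\rho=g^{2s+3}/p$.

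By~\eqref{eq:par} and Lemma~\ref{lem:lift}(1), all these systems have guard ratio at most $p^{-1/2}$ and omission rate at most $2p^{-2}+Kp^{-3}\le1/p$. They have at least $(1-p^{-1/2})^{K+1}b^2\ge b^2/2$ layers. So the lifts are defined, and their shapes are not random. The system $\cR_K$ is always sound, and its number $n$ of units satisfies
\[
b^3n'\le n\le2b^{K+3}n'.
\]
It remains to show that, with positive probability, every set of at most $b^{-18}n$ units is $S$-repairable. Fix such a set $Z$.

Unfolding the $K$ lifts, we see that $\cR_K$ contains a sample of $\cR_0$ for each pair $(\boldsymbol i,\boldsymbol x)\in[M]^K\times X^K$. We call these samples \emph{leaves}. They are independent, and their unit sets and cells are not random. For fixed $\boldsymbol i$, the $b^K$ leaves have disjoint unit sets.

Say that a leaf \emph{fails} if its intersection with $Z$ is not $(S/2+r+4)$-repairable in it. Suppose that $Z$ is not $S$-repairable in $\cR_K$. Applying Lemma~\ref{lem:lift}(3) $K$ times and using~\eqref{eq:par}, we find that for \emph{every} $\boldsymbol i$ at least $q^K=b^{K-12}$ leaves fail.

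Call a leaf \emph{dense} if $Z$ contains more than a proportion $1/(2b^3)$ of one of its cells. A dense leaf contains more than $n'/(4b^2)$ units of $Z$. For each $\boldsymbol i$, the number of dense leaves is therefore at most
\[
b^{-18}\cdot2b^{K+3}n'\cdot\frac{4b^2}{n'}=8b^{K-13}\le q^K/2.
\]

Consider a leaf that is not dense, and pull $Z$ back to $\cC$ by the random permutation. Any given $w$ units all lie in the resulting set with probability at most $(2b^3)^{-w}$. Put $t=\lfloor b^{-36}n'\rfloor+1$. By Lemma~\ref{lem:compose}(2), the leaf fails only if $t$ groups each contain $q/2$ units of this set. This has probability at most
\[
\binom{n'}{t}\left(\binom{b^3}{q/2}(2b^3)^{-q/2}\right)^t\le\big(eb^{36}2^{-q/2}\big)^t\le(2b^K)^{-t}.
\]
For fixed $\boldsymbol i$, the probability that at least $q^K/2$ non-dense leaves fail is thus at most
\[
(b^K)^{q^K/2}(2b^K)^{-tq^K/2}\le2^{-tq^K/2}.
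\]
These events are independent for the $M^K=b^{64}$ sequences $\boldsymbol i$. Moreover,
\[
\tfrac12\,tq^KM^K=\tfrac12\,tb^{K+52}>\tfrac12\,n'b^{K+16}>n.
\]
So $Z$ fails to be $S$-repairable with probability less than $2^{-n}$. A union bound over $Z$ shows that some outcome of $\cR_K$ is $d$-good. This proves Proposition~\ref{prop:step}, and with it Theorem~\ref{thm:main}. \qed

\section{Concluding remarks}\label{sec:rem}
\subsection{Random induced subgraphs}
Friedgut, Kalai and Kindler made the following conjecture in connection with Levine's hat problem; see~\cite{AFKK} and~\cite[Conjecture~1.6]{Alon}. For each $\beta\in(0,\frac12)$ there is $\delta>0$ such that, in every $n$-vertex graph with independence number $\beta n$, a uniformly random vertex subset has expected independence number at most $(\beta-\delta)n$. Alon~\cite{Alon} proved this for $\beta>\frac14$. It fails for some smaller $\beta$.

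\begin{prop}
There are $\beta>0$ and arbitrarily large graphs $G'$ with $\alpha(G')=\beta|G'|$, in which a uniformly random vertex subset has independence number $\alpha(G')$ with probability $1-o(1)$.
\end{prop}
\begin{proof}
Take $G$ and $\varepsilon$ from Theorem~\ref{thm:main} with $c=\frac13$, and fix $t$ with $2^{-t}\le\varepsilon/2$. Replace each vertex of $G$ by a clique of size $t$, joining two cliques completely when their vertices are adjacent. Then add universal vertices until there are exactly $3t\alpha(G)$ vertices. The resulting graph $G'$ has $\alpha(G')=\alpha(G)$, so $\beta=1/(3t)$. With probability $1-o(1)$, a random subset misses fewer than $\varepsilon|G|\le h(G)$ of the cliques, and then it contains an independent set of size $\alpha(G)$.
\end{proof}

\subsection{Some open problems}
The constant $\varepsilon$ in Theorem~\ref{thm:main} is extremely small, and $C$ is extremely large. It would be interesting to find the best value of $\varepsilon$ in terms of $c$, and the least chromatic number of a counterexample. In particular, we do not know whether Conjecture~\ref{conj:BET} holds for $3$-colorable graphs.

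Since the conjecture fails in general, the question becomes which hereditary classes satisfy it. Our construction does not decide the cases of string graphs and of graphs with bounded VC-dimension, both raised in~\cite{CHRX}. We have also not improved the bound $O(\sqrt n)$ for circle graphs. Finally, we do not know whether the logarithmic factor in Theorem~\ref{thm:even} can be removed.

\begin{thebibliography}{99}
\bibitem{ALXZ} J.~Ai, H.~Liu, Z.~Xu and Q.~Zhou. Piercing independent sets in graphs without large induced matching. arXiv:2403.19737, 2024.
\bibitem{Alon} N.~Alon. Hitting all maximum independent sets. arXiv:2103.05998, 2021.
\bibitem{AFKK} N.~Alon, E.~Friedgut, G.~Kalai and G.~Kindler. The success probability in Levine's hat problem, and independent sets in graphs. arXiv:2208.06858, 2022.
\bibitem{AMS} N.~Alon, A.~Moitra and B.~Sudakov. Nearly complete graphs decomposable into large induced matchings and their applications. \emph{J. Eur. Math. Soc.} 15, 2013.
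\bibitem{BCY} H.~Bai, Y.~Chang and J.~Yan. Hitting maximum independent sets in dense and highly connected graphs. arXiv:2608.18963, 2026.
\bibitem{Benes} V.~E. Bene\v{s}. \emph{Mathematical Theory of Connecting Networks and Telephone Traffic}. Academic Press, 1965.
\bibitem{CHRX} X.~Cheng, X.~Huang, M.~Rong and Z.~Xu. Sublinear hitting sets for some geometric graphs. arXiv:2404.10379, 2024.
\bibitem{CX} X.~Cheng and Z.~Xu. Bollob\'as--Erd\H{o}s--Tuza conjecture for graphs with no induced $K_{s,t}$. arXiv:2405.18264, 2024.
\bibitem{CGHLS} M.~Chudnovsky, P.~Gartland, S.~Hajebi, D.~Lokshtanov and S.~Spirkl. Tree independence number IV. Even-hole-free graphs. In \emph{Proc. SODA 2025}, pages 4444--4461.
\bibitem{CG} F.~Chung and R.~Graham. \emph{Erd\H{o}s on Graphs: His Legacy of Unsolved Problems}. A K Peters, 1999.
\bibitem{Dinur} I.~Dinur. The PCP theorem by gap amplification. \emph{J. ACM} 54, 2007.
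\bibitem{FLNRRS} E.~Fischer, E.~Lehman, I.~Newman, S.~Raskhodnikova, R.~Rubinfeld and A.~Samorodnitsky. Monotonicity testing over general poset domains. In \emph{Proc. STOC 2002}.
\bibitem{HLS} S.~Hajebi, Y.~Li and S.~Spirkl. Hitting all maximum stable sets in $P_5$-free graphs. \emph{J. Combin. Theory Ser. B} 165, 2024.
\bibitem{Hajnal} A.~Hajnal. A theorem on $k$-saturated graphs. \emph{Canad. J. Math.} 17, 1965.
\bibitem{Karp} R.~M. Karp. Reducibility among combinatorial problems. In \emph{Complexity of Computer Computations}. Plenum, 1972.
\bibitem{Leighton} F.~T. Leighton. \emph{Introduction to Parallel Algorithms and Architectures: Arrays, Trees, Hypercubes}, Section~3.2. Morgan Kaufmann, 1992.
\bibitem{Pinsker} M.~S. Pinsker. On the complexity of a concentrator. In \emph{Proc. 7th International Teletraffic Congress}, 1973.
\bibitem{Tseitin} G.~S. Tseitin. On the complexity of derivation in propositional calculus. In \emph{Studies in Constructive Mathematics and Mathematical Logic, Part II}, 1970.
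\end{thebibliography}

\end{document}
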